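# Oka's extra-zero problem in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abe, Hamano and Noguchi proved that an effective Cartier divisor $D$ on a Stein space has an extra zero if and only if $c_1(N_D)=0$. We solve the corresponding problem for local complete intersections of every codimension $p$. The exact obstruction is the Euler class of $N_D$ in complex cobordism. For each $p\ge2$ it is strictly stronger than the Chern class $c_p(N_D)$. The same method shows that an integral cohomology class of positive even degree on a Stein manifold is the class of an analytic cycle if and only if it lifts to complex cobordism.

## 1. Introduction

Throughout, $X$ is a reduced Stein space of finite dimension $n$, and $p\ge1$. Subspaces may be nonreduced or empty. We write $MU^*$ for complex cobordism. The cobordism Euler class of a complex vector bundle $V$ of rank $p$ is denoted $c_p^{MU}(V)$. Its image in integral cohomology is $c_p(V)$.

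### Known results

Given an effective divisor $D$, Oka asked in 1945 for an effective divisor $E$, disjoint from $D$, such that $D+E$ is principal. Hamano [Ha] solved special cases in dimension two and found counterexamples in higher dimensions. Abe, Hamano and Noguchi [AHN, Theorem 1.1] proved that $E$ exists if and only if the normal bundle satisfies $c_1(N_D)=0$. In particular, $E$ always exists when $n=2$.

In higher codimension, extra zeros must be analytic cycles in prescribed integral classes. The following results on such cycles are known.

- Every even-degree *rational* class on a Stein manifold is analytic (Cornalba–Griffiths [CG]).
- This fails for integral classes (Atiyah–Hirzebruch [AH]). The class of a cycle must lift to $MU^*$ (Totaro [To]).
- On a Stein manifold of even dimension $n$ and finite topology, every class in the top group $H^n(X,\mathbb Z)$ is analytic (Forstnerič–Smrekar–Sukhov [FSS]).
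- Every integral class of degree at least two vanishes off a nowhere dense analytic set (Benoist [Be]).

Guo, Kusakabe and Wang [GKW] recently showed that every cobordism class on a Stein manifold is the holomorphic pull-back of a topological class on an Oka manifold. That statement does not provide an analytic cycle.

### New results

A finite holomorphic map $M\to X$ is *lci of codimension $c$* if it factors through a closed embedding $M\subset X\times T$, where $T$ is a Stein manifold, and $M$ is locally defined there by a regular sequence of length $\dim T+c$. If its image misses $A\subset X$, it has a class $[M]\in MU^{2c}(X,A)$; see §3.

**Definition.** Let $D\subset X$ be a closed subspace locally defined by a regular sequence of length $p$. An *extra zero* of $D$ is a finite lci map $E\to X$ of codimension $p$, with image disjoint from $D$, such that $D\sqcup E$ is principal in the following sense. There are a finite lci map $W\to X$ of codimension $p-1$ and a function $h\in\mathcal O(W)$, nowhere a zero divisor, with
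$$\{h=0\}\cong D\sqcup E\qquad\text{as complex spaces over }X.$$

For $p=1$ this is exactly Oka's problem. A solution in Oka's sense gives one with $W=X$. Conversely, $W\to X$ is then finite and flat, and the norm of $h$ generates the zeroth Fitting ideal of the $\mathcal O_X$-module $\mathcal O_D\oplus\mathcal O_E$. Its divisor is therefore $D$ plus a divisor disjoint from $D$.

**Theorem A.** *$D$ has an extra zero if and only if*
$$c_p^{MU}(N_D)=0\quad\text{in }MU^{2p}(D).$$
*In that case $E$ can be chosen smooth over the regular locus of $X$.*

For a line bundle, $c_1^{MU}$ and $c_1$ both vanish exactly when the bundle is topologically trivial. Thus the case $p=1$ is the criterion of [AHN].

**Theorem B.** *Let $A\subset X$ be a closed analytic subset. Every class in $MU^{2p}(X,A)$ is the class of a finite lci map $M\to X$ of codimension $p$ whose image misses $A$. One can choose $M$ smooth over the regular locus of $X$.*

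**Corollary C.** *Let $D$ be as in Theorem A.*

1. *If $n<3p$, then $D$ has an extra zero.*
2. *If $n\le3p+1$, then $D$ has an extra zero if and only if $c_p(N_D)=0$ in $H^{2p}(D,\mathbb Z)$.*
3. *Both bounds are sharp, even for smooth $X$ and $D$. Statement 1 fails for $n=3p$. For every $p\ge2$, statement 2 fails for $n=3p+2$.*

The next corollary allows cycles with arbitrary singularities.

**Corollary D.** *Let $X$ be a Stein manifold and $A$ a closed analytic subset.*

1. *A class in $H^{2p}(X,A;\mathbb Z)$ is the class of an analytic cycle disjoint from $A$ if and only if it lifts to $MU^{2p}(X,A)$. The cycle can then be chosen effective.*
2. *Let $D$ be any analytic cycle of codimension $p$. There is an effective cycle $E$, disjoint from $D$, with $D+E$ cohomologous to zero, if and only if the class of $D$ has a lift to $MU^{2p}(X)$ that vanishes on $\operatorname{Supp}D$. This always holds when $n<3p$.*

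To my knowledge these results are new for $p\ge2$. The necessity in Corollary D is the known obstruction of [AH, To].

The proof first represents a cobordism class by equations that are continuous on $X$ and polynomial in auxiliary variables. It then encodes their relevant zeros by a map to an Oka manifold that carries a universal cycle. The first step adapts the removal of singularities method of Gromov and Eliashberg [GE]. Retaining only an open and closed part of a zero set is an idea from Voevodsky's framed correspondences. Finite lci maps model algebraic cobordism in [EHKSY]. The affine quadric in Lemma 5.2 is the model of the sphere studied in [ADF].

## 2. Standard tools

We use Cartan's Theorems A and B, Siu's theorem on Stein neighborhoods, Grauert's Oka principle for vector bundles, and the triviality of algebraic vector bundles on affine space. We also use triangulability of $(X,A)$ for closed analytic $A$, which gives neighborhood deformation retractions and homotopy extension. A function on $X$ is *smooth* if it is locally the restriction of a smooth function under a local embedding.

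**(T1) Oka principle** [Fo1, Theorem 5.4.4]. Let $f:U\to Y$ be a continuous map from a reduced Stein space to an Oka manifold, and let $A\subset U$ be a closed complex subspace. Assume either that $A$ is reduced and $f|_A$ is holomorphic, or that $f$ is holomorphic near $A$. Then $f$ is homotopic, relative to $A$, to a holomorphic map that agrees with $f$ on the complex space $A$.

**(T2) Oka varieties** [Fo1, §6.4], [Ku]. A smooth algebraic variety is Oka if it is covered by Zariski open sets, each isomorphic to an affine space minus a closed algebraic subset of codimension at least two.

**(T3) Exponential maps.** Let $f:U\to Y$ be a holomorphic map from a finite-dimensional reduced Stein space to a complex manifold. There is a holomorphic map $\exp_f$ from a neighborhood of the zero section of $f^*TY$ to $Y$. On the zero section it equals $f$ and its fiber derivative is the identity. One obtains it by composing flows of vertical vector fields on a Stein neighborhood of the graph; see [Fo2, §3].

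**(T4) Regular sequences** (Scheja–Trautmann; [BS, Chapter II]). For a complex space $U$, the set
$$U_{\le k}=\{u:\operatorname{depth}\mathcal O_{U,u}\le k\}$$
is analytic of dimension at most $k$. Functions $g_1,\dots,g_r$ with common zero set $M$ form a regular sequence at every point of $M$ if and only if
$$\dim(M\cap U_{\le k})\le k-r\quad\text{for all }k.$$
Here negative dimension means empty.

## 3. Cobordism classes of equations

This section recalls the usual class of an lci map (compare [BFM, Q]). In the definitions, the base $X$ need not be Stein.

A *presentation of codimension $c$* over $X$ consists of:

- a Stein manifold $T$ of pure dimension $d$;
- a closed set $Z\subset X\times T$ that is proper over $X$;
- a complex vector bundle $V$ of rank $d+c$ near $Z$, with a continuous section $s$ that vanishes exactly on $Z$.

Only the germ along $Z$ matters. The presentation is *framed* if $V$ is the trivial bundle.

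If $A\subset X$ misses the projection of $Z$, we define $[s]\in MU^{2c}(X,A)$ as follows. When $T=\mathbb C^d$, pull back the Thom class of $V$ by $s$. By excision this is a class on $X\times S^{2d}$ supported on $Z$, and we desuspend it. In general, embed $T$ in some $\mathbb C^a$ and first adjoin to $s$ the normal coordinate of a tubular neighborhood.

These classes have two properties.

**(P1)** They are additive for disjoint zero sets and commute with continuous base change. Hence they are invariant under homotopies, that is, presentations over $X\times[0,1]$. In particular, $[s']=[s]$ if $|s'-s|\le|s|/2$ near $Z$.

**(P2)** Let $g$ map a neighborhood of $Z$ continuously to another Stein manifold $T'$. Near its graph put $\delta_g(z,y)=\exp_{g(z)}^{-1}(y)\in T_{g(z)}T'$, using (T3) for the identity of $T'$. Then the presentation $(s,\delta_g)$ on $X\times T\times T'$ has class $[s]$.

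To see (P2), embed $T'$ in affine space. By (P1) and a bundle isomorphism, the presentation becomes $(s,y-g)$. This is homotopic to the suspension $(s,y)$.

Now let $M\subset X\times T$ define a finite lci map. A presentation with zero set $M$ is *adapted* if locally, in some continuous frame, its components are holomorphic generators of the ideal of $M$.

**Lemma 3.1.** *Adapted presentations exist, and any two are isomorphic near $M$. Their bundles restrict canonically to the normal bundle of $M$.*

*Proof.* A regular sequence $g=(g_1,\dots,g_r)$ defines a flat, hence open, map near its zeros. So a continuous matrix $\Phi$ with $\Phi g=0$ vanishes on $M$. Consequently, a continuous matrix carrying one system of $r$ generators to another agrees on $M$ with the transition matrix of the normal bundle. This proves the last assertion.

Given two adapted presentations, there are local homomorphisms $V\to V'$ taking $s$ to $s'$. All restrict to the identity of the normal bundle. A partition of unity patches them to an isomorphism near $M$.

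For existence, extend the normal bundle continuously to a bundle $V$ near $M$. Local generators determine a frame on $M$. Extend that frame and let $s_i$ be the section whose components are these generators. Locally $s_j=\Phi_{ji}s_i$ with $\Phi_{ji}|_M=1$. A partition of unity therefore gives an adapted section $\sum\chi_is_i$. ∎

Define $[M]$ to be the class of an adapted presentation. For Stein $X$ it does not depend on the embedding. Indeed, given a second embedding in $X\times T'$, extend $M\to T'$ to a holomorphic map $g$ near $M\subset X\times T$. Then $(s,\delta_g)$ is adapted to the diagonal embedding in $X\times T\times T'$, and (P2) applies.

For manifolds, $[M]$ is the usual class of a proper holomorphic map [Q]. For $D\subset X$, taking $T$ to be a point gives
$$[D]|_D=c_p^{MU}(N_D).\tag{1}$$

**Proof of necessity in Theorem A.** Let $s$ be adapted to $W\subset X\times T$, and extend $h$ holomorphically to $X\times T$. Then $(s,h)$ is adapted to $D\sqcup E$. The homotopy $(s,(1-\tau)h+\tau)$, $0\le\tau\le1$, has all its zeros in $W$ and has none when $\tau=1$. Hence $[D]+[E]=0$ in $MU^{2p}(X)$. Since $[E]|_D=0$, equation (1) gives $c_p^{MU}(N_D)=0$. ∎

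## 4. Making the equations polynomial

Fix integers $c,k\ge1$ and $m\ge\rho:=k+c$. Let $J$ be the variety of idempotent $m\times m$ matrices of rank $\rho$. Put
$$T_1=\{(P,u,\xi)\in J\times\mathbb C^m\times\operatorname{Mat}_m:\ Pu=0,\ P\xi=\xi P\},\qquad T=\mathbb C^k\times T_1.$$
Let $t$ be the first coordinate of $\mathbb C^k$, and let $T_0=\{t=0\}\subset T$.

The variety $J$ is a Zariski locally trivial bundle of affine spaces over a Grassmannian, and $T_1$ is a vector bundle over $J$. Thus $T$ and $T_0$ are smooth connected affine varieties covered by Zariski open affine spaces. With $r=m+m^2$, we have
$$d:=\dim T=r-c.$$
Define $L:T_1\to\mathbb C^r=\mathbb C^m\times\operatorname{Mat}_m$ by $L(P,u,\xi)=(u,P+\xi)$.

**Lemma 4.1.** *Let $\sigma$ be a presentation of codimension $c$ on $X\times\mathbb C^k$, with zero set $Z$. Suppose its bundle is $\operatorname{im}\kappa$ for a continuous map $\kappa$ into $J$. Put $\hat\kappa=(\kappa,0,0)\in T_1$. Then*
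$$s(z,y)=L(y)+(\sigma(z),-\kappa(z)),\tag{2}$$
*restricted to a neighborhood of the graph of $\hat\kappa|_Z$, is a framed presentation on $X\times T$ with $[s]=[\sigma]$.*

*Proof.* Relative to $\mathbb C^m=\operatorname{im}P\oplus\ker P$, the space $T_PJ$ consists of the off-diagonal block matrices. The matrices commuting with $P$ are the block diagonal ones. So $dL$ at $(P,0,0)$ is injective, with image $\ker P\times\operatorname{Mat}_m$. Writing $\delta=\delta_{\hat\kappa}$, we get
$$s=(\sigma,0)+dL(\delta)+O(|\delta|^2).$$
The linear part is the image of $(\sigma,\delta)$ under a bundle isomorphism. Apply (P1) and (P2). ∎

Put $\ell=2n+1$. Let $H$ and $H'$ be the spaces of functions on $T$ given by ambient polynomials of degree at most $\ell$ and $\ell-1$, respectively. Elements of $H'$ take arbitrary prescribed values at any $\ell$ distinct points.

Choose polynomials $z_1,\dots,z_d$ defining a finite map $T\to\mathbb C^d$. Choose $\mu\ge1$ so that every element of $H$ is $O(|z|^{\mu-1})$ at infinity on $T$. Define the affine spaces
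$$B=\prod_{j=1}^d(z_j^\mu+H),\qquad \mathcal S=B\times H^c.$$
Elements of $\mathcal S$ are polynomial maps $T\to\mathbb C^r$. We regard a map $X\to\mathcal S$ also as a map $X\times T\to\mathbb C^r$.

**Lemma 4.2.** *Let $s$ be a framed presentation on $X\times T$ with zero set $Z$, and let $A$ be a closed set missing the projection of $Z$. Let $D\subset X$ be a closed analytic set, possibly empty, and put $\Delta=D\times T_0$. Suppose $s^*:X\to\mathcal S$ is smooth and $|s^*-s|\le|s|/2$ on a neighborhood of $Z\cap\Delta$ in $\Delta$.*

*Then there are a continuous map $\tilde s:X\to\mathcal S$ and an open and closed subset $\tilde Z$ of its zero set such that:*

- *$(\tilde s,\tilde Z)$ is a presentation with class $[s]\in MU^{2c}(X,A)$;*
- *$\tilde s=s^*$ on $\Delta$, and $\tilde Z\cap\Delta=Z\cap\Delta$.*

*Proof.* **Preparation.** Choose a small open neighborhood $\Omega$ of $Z$ whose closure is proper over $X$ and misses $A\times T$. Extend $s^*-s$ continuously from $\Omega\cap\Delta$ to $\Omega$, and truncate the extension radially to have norm at most $|s|/2$. After adding it to $s$, we may assume that $s=s^*$ on $\Omega\cap\Delta$.

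Choose a smooth real function $\psi$ on $X\times T$ that equals $-1$ near $Z$ and $1$ outside $\Omega$. Add to it
$$\operatorname{Re}\theta_0(w)/(1+|w|^2)^\ell,\qquad\theta_0\in H',$$
where $\theta_0$ is so small that this term has modulus below $1/2$. Put $C=\{\psi=0\}$. The set $\{\psi\le0\}$ lies in $\Omega$ and is proper over $X$, and $s$ has no zero on $C$.

Stratify $X$ by complex manifolds $X_\alpha$. Let $C_\alpha$ be the set of $(x,w_1,\dots,w_\ell)\in X_\alpha\times T^\ell$ for which the $w_i$ are distinct and all $(x,w_i)$ lie in $C\setminus\Delta$. By interpolation and Sard's theorem, for almost every $\theta_0$ each $C_\alpha$ is a manifold with
$$\dim_{\mathbb R}C_\alpha\le2n+(2d-1)\ell<2d\ell\le2(r-1)\ell.\tag{3}$$
The last inequality uses $c\ge1$. Fix such a $\theta_0$.

We shall deform $s$ on $\Omega$, keeping it fixed on $\Delta$ and without zeros on $C$. Any such deformation is a homotopy of presentations with zero sets $\{s=0,\ \psi<0\}$. First, by a sufficiently fine approximation on $\Omega\setminus\Delta$, make $s$ smooth there.

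Choose a smooth function $\eta\ge0$ on $X$ with zero set $D$. Call the component $s_j$ *special* if
$$s_j(x,w)=s_j^*(x,w)+t(w)\theta_x(w)+\eta(x)\theta'_x(w)$$
for smooth maps $\theta,\theta':X\to H'$. We need the following observation.

> $(*)$ Fix $x$ and at most $\ell$ distinct points $w_i$ with $(x,w_i)\notin\Delta$. The functions $t\theta+\eta(x)\theta'$, with $\theta,\theta'\in H'$, take arbitrary prescribed values at the $w_i$.

If $x\notin D$, use $\theta'$. If $x\in D$, then all $t(w_i)\ne0$, and we use $\theta$.

**Induction.** Suppose $s_1,\dots,s_{j-1}$ are special. Write $s'=(s_i)_{i\ne j}$. For each $i\ne j$, add to $s_i$ the term
$$\epsilon(x)\bigl(t\theta_i+\eta(x)\theta_i'\bigr),$$
with $\theta_i,\theta_i'$ in the unit ball of $H'$. Since $C$ is proper over $X$, we can choose the smooth function $\epsilon>0$ so small that no such change creates a zero on $C$. Special components remain special.

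By $(*)$, the evaluation map $C_\alpha\to\mathbb C^{(r-1)\ell}$ given by $s'$ depends submersively on the parameters $\theta_i,\theta_i'$. By (3) and Sard's theorem, it misses zero for almost every choice. We may thus assume that $s'$ has fewer than $\ell$ zeros on each fiber of $C\setminus\Delta\to X$.

The set $K=C\cap\{s'=0\}$ is proper over $X$, and $s_j$ has no zero on it. Fix $x_0\in X$. By $(*)$, some function $v=s_j^*+t\theta+\eta\theta'$ agrees with $s_j$ on the fiber of $K\setminus\Delta$ over $x_0$. It agrees with $s_j$ on $\Delta$ automatically. By properness,
$$|v-s_j|<|s_j|$$
on $K$ over a neighborhood of $x_0$.

This inequality is convex in $v$. A smooth partition of unity on $X$ therefore gives a special function $\tilde s_j$ that satisfies it on all of $K$. The linear homotopy from $s_j$ to $\tilde s_j$ creates no zero of $s$ on $C$.

After $r$ steps all components are special, and so define a map $\tilde s:X\to\mathcal S$. Take $\tilde Z=\{\tilde s=0,\ \psi<0\}$. ∎

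## 5. An Oka manifold with a universal cycle

Let $\mathcal V=\{(q,w)\in B\times T:q(w)=0\}$. Solving for the constant terms of $q$ identifies $\mathcal V$ with the product of $T$ and an affine space. Thus $\mathcal V$ is smooth, of the same dimension as $B$.

By the choice of $\mu$, the affine morphism $\mathcal V\to B$ is proper. It is therefore finite, and hence flat. So the algebras $R_q=\mathbb C[T]/(q_1,\dots,q_d)$ form an algebraic vector bundle $\mathcal R$ over $B$.

Consider the quadric and linear subspace
$$Q=\Bigl\{[x:y]\in\mathbb P^{2c+1}:\sum_{i=0}^cx_iy_i=0\Bigr\},\qquad\Lambda=\{x=0\}\subset Q.$$
For a tangent hyperplane $\lambda$, stereographic projection identifies $Q_\lambda=Q\setminus\lambda$ with $\mathbb C^{2c}$. In this chart, $\Lambda\cap Q_\lambda$ is empty or an affine subspace of codimension $c$. Every finite subset of $Q$ lies in some $Q_\lambda$.

Let $Y$ be the Weil restriction of $Q\times\mathcal V$ along $\mathcal V\to B$. It is a separated scheme of finite type [BLR, §7.6]. It parametrizes the pairs
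$$(q,\alpha),\qquad q\in B,\quad\alpha:\operatorname{Spec}R_q\to Q.$$
Define closed subschemes of $Y\times T$, both finite over $Y$, by
$$\mathcal M=\{(q,\alpha,w):q(w)=0,\ \alpha(w)\in\Lambda\},\qquad\mathcal M_0=\mathcal M\cap\{t=0\}.$$

Let $Y^\emptyset\subset Y$ be the open set over which $\mathcal M$ is empty. Let $Y'\subset Y$ be the open set over which the fibers of $\mathcal M_0$ have length at most one. Over $Y'$ the finite map $\mathcal M_0\to Y$ is a closed embedding. Denote its image by $\Sigma$.

**Proposition 5.1.** *The schemes $\mathcal M$ and $\mathcal M_0$ are smooth, of codimensions $r$ and $r+1$ in $Y\times T$. The varieties $Y$, $Y^\emptyset$ and $\Sigma$ are smooth and Oka.*

*Proof.* The condition that $\alpha$ land in $Q_\lambda$ defines an open set $Y_\lambda\subset Y$. It is the total space of $\mathcal R^{\oplus2c}$ over $B$, hence an affine space. These sets cover $Y$, so $Y$ is smooth and Oka by (T2).

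A hyperplane defined by a linear form in $x$ alone is tangent to $Q$ and contains $\Lambda$. Every finite subset of $Q\setminus\Lambda$ misses such a hyperplane. Hence $Y^\emptyset$ is a union of charts $Y_\lambda$, and it is Oka.

In a chart meeting $\Lambda$, choose coordinates with $\Lambda\cap Q_\lambda=0\times\mathbb C^c$. Write $\alpha=(\alpha',\alpha'')\in R_q^c\times R_q^c$. There $\mathcal M$ is defined by
$$q(w)=0,\qquad\alpha'(w)=0.$$
It is a vector bundle over $\mathcal V$, because evaluation $R_q\to\mathbb C$ is surjective. This proves the assertions on smoothness and codimension. It also shows that $\mathcal M_0$ is covered by Zariski open affine spaces, since $T_0$ is.

It remains to show that $\Sigma$, viewed as an open subset of $\mathcal M_0$, has complement of codimension at least two. Fix $w\in T_0$. If $(q,\alpha,w)$ lies in the complement, the fiber of $\mathcal M_0$ over $(q,\alpha)$ contains a subscheme $\zeta\subset T_0$ of length two through $w$. Such subschemes form a family of dimension $d-1$.

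For fixed $\zeta$, the condition $q|_\zeta=0$ imposes $d$ further independent linear conditions, since $H\to\mathcal O(\zeta)$ is surjective. Then $\alpha'|_\zeta=0$ imposes $c$ more. The complement thus has codimension at least $d+c-(d-1)=c+1\ge2$, and (T2) applies. ∎

We obtain a class $[\mathcal M]\in MU^{2c}(Y,Y^\emptyset)$. Let $N_{\mathcal M}$ be the normal bundle of $\mathcal M$ in $Y\times T$. The normal bundle $\nu$ of $\Sigma$ in $Y$ has rank $c+1$, and
$$\nu=\operatorname{coker}\bigl(TT_0\to N_{\mathcal M}\bigr)\big|_\Sigma.\tag{4}$$

**Lemma 5.2.** *Let $s=(q,b):X\to\mathcal S$ be continuous, and let $Z$ be open and closed in its zero set. There is a continuous map $f:X\to Y$ with these properties.*

1. *The fiber of $\mathcal M$ over $f(x)$ is the part of the scheme $\{s(x,\cdot)=0\}$ supported on $Z_x$.*
2. *An adapted presentation of $\mathcal M$ pulls back to a presentation isomorphic to $(s,Z)$.*
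3. *The pull-back of $N_{\mathcal M}$ to $Z$ has a trivialization in which $T_wT\to N_{\mathcal M}$ becomes $d_ws$.*

*Proof.* Let $\tilde Y$ be the space of tuples $(q,b,e,a)$, with $(q,b)\in\mathcal S$, $e\in R_q$ and $a\in R_q^c$, satisfying
$$e(1-e)=a\cdot b\quad\text{in }R_q.\tag{5}$$
The derivative of this equation in $(e,a)$ is $(1-2e)\dot e-\dot a\cdot b$. It is surjective, because $(1-2e)^2+4a\cdot b=1$. Hence $\tilde Y$ is a manifold and $\tilde Y\to\mathcal S$ is a submersion. It follows that $(q(w),b(w))$ is a submersion $\tilde Y\times T\to\mathbb C^r$.

Define $\tilde Y\to Y$ by $\alpha=[(e,b):(e-1,a)]$. The pull-back of $\mathcal M$ is given by $q(w)=b(w)=e(w)=0$. On $\{q(w)=b(w)=0\}$ the function $e$ takes only the values $0$ and $1$. Near its zeros, $e=a\cdot b/(1-e)$ modulo $q$. So the pull-back of $\mathcal M$ is an open and closed part of the submanifold $\{q(w)=b(w)=0\}$, and $(q,b)$ is adapted to it.

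By Lemma 3.1, all three assertions now follow once we find a continuous solution $(e,a)$ of (5) over $X$ such that, on the zero set of $s$, the function $e$ vanishes exactly on $Z$. We work in the sheaf of rings of continuous sections of $q^*\mathcal R$.

Near $x_0\in X$, split $\{q_x=0\}$ into the part close to $Z_{x_0}$ and the rest. Let $e_i$ be the idempotent equal to $0$ on the first part and $1$ on the second. As $Z$ is open and closed, $e_i$ has the required zeros for $x$ near $x_0$.

On an overlap, $\varepsilon=(e_i-e_j)^2$ is an idempotent, and the components of $b$ have no common zero on its support. The bundle map $(\varepsilon q^*\mathcal R)^c\to\varepsilon q^*\mathcal R$ given by $a\mapsto a\cdot b$ is therefore surjective. Thus $e_i-e_j=\varepsilon(e_i-e_j)$ lies locally in the ideal $(b)$.

Put $e=\sum\chi_ie_i$ for a partition of unity $(\chi_i)$. Locally $e\equiv e_i$ modulo $(b)$. Hence $e$ has the required zeros, and (5) is locally solvable for $a$. A second partition of unity gives a global $a$. ∎

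## 6. General position

**Lemma 6.1.** *Let $Y$ be an Oka manifold and $T$ a Stein manifold. Let $\mathcal N_i\subset Y\times T$ be finitely many closed submanifolds, finite over $Y$, of codimensions $\dim T+c_i$. Let $f:X\to Y$ be holomorphic, and let $A\subset X$ be a closed complex subspace.*

*Then $f$ is homotopic relative to $A$ to a holomorphic map $f'$, equal to $f$ on the complex space $A$, whose pull-backs $\pi_i:M_i\to X$ of the $\mathcal N_i$ are smooth over $X_{\rm reg}\setminus A$. Moreover, $\pi_i$ is lci of codimension $c_i$ provided that*
$$\dim\bigl(\pi_i(M_i)\cap A\cap X_{\le k}\bigr)\le k-c_i\quad\text{for all }k.\tag{6}$$

*Proof.* Stratify $X\setminus A$ by complex manifolds, compatibly with the sets $X_{\le k}$, taking the components of $X_{\rm reg}\setminus A$ as strata. We make the restriction of $f\times\mathrm{id}_T$ over each stratum transverse to every $\mathcal N_i$.

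Over a compact subset $K$ of a stratum, this is an open condition on $f$. To achieve it, apply (T1) to the Stein space $f^*TY$ and the first infinitesimal neighborhood of its zero section. This lets us assume that $\exp_f$ is defined on all of $f^*TY$.

By Cartan's Theorem A, choose sections $v_1,\dots,v_b$ of $\mathcal I_A\cdot f^*TY$ that span the fibers over $K$. The maps
$$f_\tau=\exp_f\Bigl(\sum\tau_jv_j\Bigr),\qquad\tau\in\mathbb C^b,$$
all equal $f$ on $A$, and the family is submersive in $\tau$ near $K\times\{0\}$. By Sard's theorem, $f_\tau$ has the required transversality over $K$ for some arbitrarily small $\tau$.

Repeat this for a countable family of compact sets covering the strata. Make the $j$th homotopy smaller than $2^{-j}$ on the $j$th set of a compact exhaustion of $X$, using a complete metric on $Y$. Also make it small enough that all earlier transversality conditions survive in the limit. The maps and homotopies converge and give $f'$.

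Transversality gives smoothness over $X_{\rm reg}\setminus A$, and
$$\dim\pi_i^{-1}(X_{\le k}\setminus A)\le k-c_i.$$
Together with (6) and finiteness, this gives $\dim\pi_i^{-1}(X_{\le k})\le k-c_i$. Now $M_i$ is locally defined by $\dim T+c_i$ functions, and $(X\times T)_{\le k+\dim T}=X_{\le k}\times T$. By (T4), these functions form a regular sequence. ∎

## 7. Proofs of the theorems

Let $\mathrm{Th}$ be the Thom space of the tautological bundle over the Grassmannian of $\rho$-planes in $\mathbb C^m$. Let $(K,K')$ be a finite-dimensional CW pair, and take $\rho=j+p$ with $j$ and $m-\rho$ large. Then $MU^{2p}(K,K')$ is the set of homotopy classes of maps
$$K\times S^{2j}\to\mathrm{Th},\qquad S^{2j}=\mathbb C^j\cup\{\infty\},$$
that send $K'\times S^{2j}$ and $K\times\{\infty\}$ to the base point.

Identify planes with orthogonal projections. Off the preimage of the base point, such a map is then a pair $(\kappa,\sigma)$ as in Lemma 4.1, and it represents the class $[\sigma]$.

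### Proof of Theorem B

Represent $\gamma\in MU^{2p}(X,A)$ in this way, and take $c=p$, $k=j$. Apply Lemma 4.1, Lemma 4.2 with $D=\emptyset$, and Lemma 5.2. We obtain a continuous map
$$f:(X,A)\to(Y,Y^\emptyset),\qquad f^*[\mathcal M]=\gamma.$$

Since $Y^\emptyset$ is Oka, $f|_A$ is homotopic in $Y^\emptyset$ to a holomorphic map. Extend this homotopy to $X$. Since $Y$ is Oka, (T1) then makes $f$ holomorphic on $X$ by a homotopy relative to $A$.

Apply Lemma 6.1 to $\mathcal M$. Condition (6) is vacuous, so the pull-back $M\to X$ is finite lci of codimension $p$. It misses $A$ and is smooth over $X_{\rm reg}$. An adapted presentation of $\mathcal M$ pulls back to an adapted presentation of $M$. Hence $[M]=\gamma$. ∎

### Proof of sufficiency in Theorem A

Assume $c_p^{MU}(N_D)=0$, and let $\mathcal I$ be the ideal sheaf of $D$.

**Step 1: an equation for $D$.** By Cartan's theorems, $N_D$ is the image of an idempotent $m_0\times m_0$ matrix over $\mathcal O(D)$. Extend its entries to $X$. Near $D$, take the spectral projection for the eigenvalues close to $1$. Its image is a holomorphic bundle $F\subset U\times\mathbb C^{m_0}$ on a neighborhood $U$ of $D$, with $F|_D=N_D$.

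The identity of $N_D$ is a section of $N_D\otimes\mathcal I/\mathcal I^2\subset(\mathcal I/\mathcal I^2)^{m_0}$. Lift it to $\mathcal I(X)^{m_0}$ and project to $F$. By Nakayama's lemma, after shrinking $U$ the resulting section $\phi$ of $F$ has zero space exactly $D$.

**Step 2: a continuous map.** For $p\ge2$ we use §§4–5 with $c=p-1$. We construct a continuous map $f:X\to Y$ such that
$$f(D)\subset\Sigma,\qquad(f|_D)^*\nu\cong N_D\ \text{ topologically}.\tag{7}$$

The class $c_p^{MU}(N_D)$ is represented by the map
$$G_0:D\times S^{2j}\to\mathrm{Th},\qquad G_0(x,v)=(v,0)\in\mathbb C^j\oplus F_x\subset\mathbb C^m.$$
For large $j$ and $m$, there is a homotopy $G_\tau$ from $G_0$ to the constant map $G_1$, fixed on $D\times\{\infty\}$. Let $G_\tau$ be constant for $\tau\ge1$.

Choose a retraction $\varrho$ from a neighborhood of $D$ onto $D$. Choose a continuous function $\chi:X\to[0,1]$ that vanishes on $D$ and equals $1$ outside a smaller closed neighborhood. Put
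$$G(x,t,v)=G_{|t|+\chi(x)}(\varrho(x),v),\qquad t\in\mathbb C,$$
with value the base point where $\chi=1$. The preimage of the zero section is closed in $X\times\{|t|\le1\}\times S^{2j}$, so it is proper over $X$. Thus $G$ gives a presentation of codimension $p-1$ on $X\times\mathbb C^k$, where $k=j+1$.

Apply Lemma 4.1 to obtain $(s,Z)$. For $x\in U$, let $\kappa(x)$ be the orthogonal projection onto $\mathbb C^j\oplus F_x$, and put $g(x)=(0,\hat\kappa(x))\in T_0$. Near $Z\cap\Delta$ in $\Delta=D\times T_0$, formula (2) reads
$$s(x,0,v,y)=L(y)+\bigl((v,0),-\kappa(x)\bigr).\tag{8}$$
The set $Z\cap\Delta$ is the graph of $g|_D$. At $g(x)$ the differential of (8) along $T_0$ is injective, and its image is $(\mathbb C^j\oplus\ker\kappa(x))\times\operatorname{Mat}_m$. Its cokernel is therefore $F_x$.

The right side of (8) is affine linear in the ambient coordinates of $T$. For $i\le d$, add to its $i$th component the polynomial $z_i^\mu$ minus the first-order Taylor polynomial of $z_i^\mu$ at $g(x)$. This gives a smooth map $U\to\mathcal S$. Using a cutoff in the affine space $\mathcal S$, we obtain a smooth map $s^*:X\to\mathcal S$ equal to it near $D$.

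On $\Delta$ near the graph of $g$, we have $s^*-s=O(|w-g(x)|^2)$, while $|s|$ is bounded below by a positive multiple of $|w-g(x)|$. Both estimates are locally uniform in $x$. So Lemma 4.2 applies. Let $f$ be the map that Lemma 5.2 associates to $(\tilde s,\tilde Z)$.

For $x\in D$, Lemma 5.2(1) shows that the fiber of $\mathcal M_0$ over $f(x)$ is the reduced point $g(x)$. Hence $f(x)\in\Sigma$. Lemma 5.2(3) and (4) identify $(f|_D)^*\nu$ with the cokernel $F|_D$. This proves (7).

For $p=1$, take instead $Y=\mathcal M=\mathbb C$ with coordinate $t$, let $T$ be a point, and put $\mathcal M_0=\Sigma=\{0\}$ and $Y'=Y$. The bundle $N_D$ is topologically trivial, so $f=0$ satisfies (7). The remaining steps apply to all $p$.

**Step 3: a holomorphic map.** Shrink $U$ to a Stein neighborhood on which $f|_D$ extends continuously to a map into $\Sigma$ that pulls $\nu$ back to a bundle isomorphic to $F$. Since $\Sigma$ is Oka, this extension is homotopic to a holomorphic map $f_0:U\to\Sigma$. By Grauert's theorem, $f_0^*\nu\cong F$ holomorphically.

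Split $f_0^*TY\cong f_0^*T\Sigma\oplus F$, and near $D$ define
$$f_1=\exp_{f_0}\circ\,\phi.$$
Let $u=(u_1,\dots,u_p)$ be local defining functions of $\Sigma$. For small $\xi\in F$ we can write $u(\exp_{f_0}\xi)=\Phi(\xi)\xi$, where $\Phi$ is holomorphic and invertible. Hence the functions $u_i\circ f_1$ generate $\mathcal I$.

On the underlying set of $D$, the map $f_1$ equals $f_0$ and is homotopic to $f$. By homotopy extension, its restriction to a closed regular neighborhood of $D$ extends continuously to $X$. By (T1), there is a holomorphic map $f_2:X\to Y$ that equals $f_1$ on the subspace $A$ defined by $\mathcal I^2$.

**Step 4: the extra zero.** Apply Lemma 6.1 to $f_2$, this subspace $A$, and the two manifolds $\mathcal M$ and $\mathcal M_0$. Condition (6) holds for both, since (T4) gives $\dim(D\cap X_{\le k})\le k-p$ for all $k$. Call the resulting map $f'$.

Let $W$ be the pull-back of $\mathcal M$ by $f'$, and put $h=t|_W$. The local equations of $W$ form a regular sequence, and they still do after $t$ is appended. Thus $W\to X$ is finite lci of codimension $p-1$, and $h$ is nowhere a zero divisor. The space $\{h=0\}$ is the pull-back of $\mathcal M_0$.

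A neighborhood of $D$ is mapped by $f'$ into $Y'$, over which $\mathcal M_0\cong\Sigma$. Since
$$u_i\circ f'\equiv u_i\circ f_1\pmod{\mathcal I^2},$$
Nakayama's lemma shows that the $u_i\circ f'$ generate $\mathcal I$ near $D$. So the entire part of $\{h=0\}$ over some neighborhood of $D$ maps isomorphically onto $D$.

It follows that $\{h=0\}=D\sqcup E$, where $E\to X$ is finite lci of codimension $p$ and misses $D$. By Lemma 6.1, $E$ is smooth over $X_{\rm reg}$. ∎

## 8. Proofs of the corollaries

### Proof of Corollary C

By Hamm's theorem [Hm], $D$ has the homotopy type of a CW complex of dimension at most $\dim D\le n-p$. If $n-p<2p$, then $MU^{2p}(D)=0$.

If $n-p\le2p+1$, the groups $H^{2p+2i}(D,\pi_{2i}MU)$ vanish for $i\ge1$. By the Atiyah–Hirzebruch spectral sequence, $MU^{2p}(D)\to H^{2p}(D,\mathbb Z)$ is then injective. Statements 1 and 2 follow from Theorem A.

For sharpness, let $V$ be a complex vector bundle of rank $p$ on a compact real analytic manifold $K$. By Grauert's theorems, $K$ has a Stein complexification $D$ that deformation retracts onto it, and $V$ extends to a holomorphic bundle on $D$. The total space $X$ is Stein of dimension $\dim_{\mathbb R}K+p$. Its zero section has normal bundle $V$.

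*Dimension $3p$.* Take $K=(S^2)^p$, and let $V$ be the sum of the Hopf line bundles of the factors. Then $c_p(V)\ne0$, so there is no extra zero.

*Dimension $3p+2$.* Put $P=S^4\wedge\mathbb{RP}^2\simeq S^5\cup_2e^6$. The generator of $\pi_5(S^4)=\mathbb Z/2$ extends to a map $\beta:P\to S^4$. Let $V_2$ be the pull-back of the rank two Hopf bundle, whose Euler class is a generator $\iota$ of $MU^4(S^4)$. Since $H^4(P,\mathbb Z)=0$, we have $c_2(V_2)=0$.

Suppose that $c_2^{MU}(V_2)=\beta^*\iota$ vanished. Then $\iota$ would extend to a cobordism class on the mapping cone $S^4\cup e^6\cup e^7$. In the mod 2 cohomology of this cone, $Sq^2$ is nonzero in degree four and $Sq^1$ is nonzero in degree six. So $Sq^3=Sq^1Sq^2$ would be nonzero on the reduction of a cobordism class. This is impossible, because $H^3(MU,\mathbb Z/2)=0$. Hence $c_2^{MU}(V_2)\ne0$.

Now take
$$K=S^4\times\mathbb{RP}^2\times(S^2)^{p-2},$$
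and let $V$ be the sum of the pull-back of $V_2$ and the $p-2$ Hopf line bundles. The collapse $S^4\times\mathbb{RP}^2\to P$ splits stably, so it is injective on $MU^*$. Exterior multiplication by the Euler class of the Hopf line bundle on $S^2$ is also injective. Therefore $c_p(V)=0$ but $c_p^{MU}(V)\ne0$. Here $n=3p+2$. ∎

### Proof of Corollary D

Resolve the singularities of the components of an analytic cycle disjoint from $A$, and repeat each according to its multiplicity. The positive and negative parts give proper holomorphic maps from manifolds to $X$ that miss $A$. The difference of their classes in $MU^{2p}(X,A)$ lifts the class of the cycle.

Conversely, Theorem B represents any lift by a finite holomorphic map $\pi:M\to X$ from a manifold, missing $A$. Its image in cohomology is the class of the effective cycle $\pi_*M$. This proves statement 1.

Statement 2 follows by taking $A=\operatorname{Supp}D$ and using the exact sequence
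$$MU^{2p}(X,A)\to MU^{2p}(X)\to MU^{2p}(A).$$
The class of $D$ always has a lift to $MU^{2p}(X)$, and the last group vanishes when $n<3p$. ∎

**Remark.** In Theorem A one cannot require $W\to X$ to be an embedding. If it were, $h$ would give a trivial quotient line bundle of $\mathcal I/\mathcal I^2$, and hence a nowhere vanishing section of $N_D$. The nontrivial rank two bundle on $S^5$, given by $\pi_4(U(2))=\mathbb Z/2$, has no such section, because all line bundles on $S^5$ are trivial. Yet $MU^4(S^5)=0$, so the corresponding zero section has an extra zero.
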